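\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Blowup and global regularity for supercritical CGL]{Blowup and global regularity for energy-supercritical defocusing complex Ginzburg-Landau equations on three-dimensional Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing complex Ginzburg-Landau equation $\partial_tu=z(\Delta_gu-|u|^{p-1}u)$, $\Re z>0$, beyond the energy-critical power $p=5$ on an arbitrary closed three-dimensional Riemannian manifold. If $|\Im z|\ge15\Re z$, then for all large $p$ there are smooth data of arbitrarily small energy whose solutions blow up in finite time. The blowup is self-similar, and the profile is constructed without computer assistance. If $|\Im z|\le\sqrt2\,\Re z$, then for every $p>1$ all bounded data give global solutions, which obey a decay estimate independent of the datum and a fast/slow dichotomy. The second result follows from a monotonicity formula valid in all dimensions. For the equation with two dispersion coefficients, this formula gives a region of global regularity which does not shrink as $p\to\infty$.
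\end{abstract}

\maketitle

\section{Introduction}

The complex Ginzburg-Landau equation (CGL) is a standard amplitude equation in superconductivity, optics and pattern formation. It connects the semilinear heat equation, which has a maximum principle, with the nonlinear Schr\"odinger equation (NLS), which has none.

All manifolds below are smooth and connected, and closed means compact without boundary. On a three-dimensional Riemannian manifold $(\M^3,g)$ we consider
\begin{equation}\label{CGL}
\partial_tu-z\Delta_gu=-zf(u),\qquad u(0)=u_0,\qquad f(u)=|u|^{p-1}u,
\end{equation}
where $\Re z>0$ and $p>1$. Both the mass $\|u\|_{L^2}^2$ and the energy
\[
E(u)=\int_{\M^3}\Big(\frac12|\nabla_gu|^2+\frac1{p+1}|u|^{p+1}\Big)
\]
decrease along the flow. The equation is energy-supercritical when $p>5$.

Cheng-Lyu-Sun-Zheng \cite{CLSZ} proved global well-posedness of \eqref{CGL} on closed three-manifolds for $1<p\le5$, and described the long time behavior of all solutions. They point out that the bound on $p$ is unnecessary for real $z$, and that for non-real $z$ it is the lack of a maximum principle that confines their analysis to the energy space. The classical theory of Doering-Gibbon-Levermore \cite{DGL} and Ginibre-Velo \cite{GV1,GV2} reaches some supercritical powers. In dimension $d$ it uses the $L^q$ norm, which is nonincreasing if $|\Im z|/\Re z\le2\sqrt{q-1}/(q-2)$ and controls the solution if $q>d(p-1)/2$. For a fixed non-real $z$ this covers a bounded range of $p$. Global solutions with $\Delta u,f(u)\in L^2_{t,x}$ exist for all $p$ (see \cite{OY,KO}), but this regularity does not imply boundedness.

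The known singular solutions of CGL are of focusing type. Either the nonlinearity is a source \cite{CDW,MZ}, or the linear and nonlinear dispersions have opposite signs \cite{PS,DF,DS}. For the defocusing NLS, formally the case $\Re z=0$, blowup was proved by Merle-Rapha\"el-Rodnianski-Szeftel \cite{MRRS} in certain dimensions $d\ge5$, and in \cite{OAI} on $\mathbb T^{12}$ for a large power. Buck-Carballeira-G\'omez-Serrano-Shi \cite{BCGS} recently obtained it for $(d,p)=(3,27)$, $(4,9)$, $(5,7)$ by a computer-assisted proof.

This leaves the basic question about \eqref{CGL}: is it globally regular for all powers, like the heat equation? We show that the answer depends on $z$, and that both answers occur in explicit sectors. To our knowledge, our first result is the first example of blowup for the three-dimensional defocusing CGL.

\begin{theorem}[Finite time blowup]\label{thB}
Let $\M^3$ be closed or $\R^3$, let $x_0\in\M^3$, and assume
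\[
|\Im z|\ge15\Re z>0 .
\]
There is $p_0=p_0(z)$ such that the following holds for every real $p\ge p_0$. There exist $\omega\in\R$, a smooth function $\Phi:[0,\infty[\,\to\C$ with $|\Phi(r)|\sim(1+r)^{-\frac2{p-1}}$, a time $T>0$ and $u_0\in C_c^\infty(\M^3)$ such that the solution of \eqref{CGL} exists on $[0,T[$ and
\begin{equation}\label{blow}
\lim_{t\to T}\ \sup_{x\in\M^3}\Big|(T-t)^{\frac1{p-1}+i\omega}u(t,x)-\Phi\Big(\frac{d_g(x,x_0)}{\sqrt{T-t}}\Big)\Big|=0 .
\end{equation}
In particular $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$. The mass and energy of $u_0$ can be taken arbitrarily small.
\end{theorem}

In a wide sector around the real axis, on the other hand, no restriction on the power is needed.

\begin{theorem}[Global regularity and asymptotics for all powers]\label{thA}
Let $\M^3$ be closed, let $p>1$ be arbitrary, and assume $\Re z>0$ and
\[
|\Im z|\le\sqrt2\,\Re z .
\]
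For every $u_0\in L^\infty(\M^3)$, equation \eqref{CGL} has a unique global bounded solution. It is classical for $t>0$, and there are $C,\lambda>0$, independent of $u_0$, such that:
\begin{enumerate}
\item[(i)] $\|u(t)\|_{L^\infty}\le Ct^{-\frac1{p-1}}$ for all $t>0$.
\item[(ii)] The spatial mean $m(t)$ of $u(t)$ satisfies $\|u(t)-m(t)\|_{H^1}\le Ce^{-\lambda t}$ for $t\ge1$.
\item[(iii)] Either $\|u(t)\|_{H^1}$ decays exponentially (fast solution), or there is $\theta_\infty\in\R$ such that, as $t\to\infty$,
\[
m(t)=\big((p-1)t\Re z\big)^{-\frac1{p-1}}\exp\Big(i\theta_\infty-\frac{i\Im z}{(p-1)\Re z}\ln t\Big)\big(1+O(t^{-1})\big)
\]
(slow solution).
\end{enumerate}
\end{theorem}

The global existence is a special case of a result for the general equation
\begin{equation}\label{GCGL}
\partial_tu=(1+ia)\Delta_gu-(1+ib)f(u)+\gamma u,\qquad a,b,\gamma\in\R .
\end{equation}
With $(ab)_-=\max\{-ab,0\}$, we define
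\[
\eta=\frac{|a|(|a|+|b|)}{2\big(1-\sqrt{d(ab)_-}\big)}\qquad\text{whenever }d(ab)_-<1 .
\]

\begin{theorem}[The general CGL equation in dimension $d$]\label{thC}
Let $\M^d$ be closed or $\R^d$. Assume $d(ab)_-<1$ and
\begin{equation}\label{cond}
\frac{d\eta}{1+\eta}<\frac{2(p+1)}{p-1}.
\end{equation}
Then for every $u_0\in L^\infty(\M^d)$, equation \eqref{GCGL} has a unique global bounded solution, and
\begin{equation}\label{univ}
\|u(t)\|_{L^\infty}\le C\big(1+t^{-\frac1{p-1}}\big),\qquad t>0,
\end{equation}
with $C$ independent of $u_0$. If $(d-2)\eta\le2$, then \eqref{cond} holds for every $p>1$.
\end{theorem}

\begin{remark}[The gradient case]\label{rem1}
After a change of time scale, \eqref{CGL} is \eqref{GCGL} with $\gamma=0$ and $a=b=\Im z/\Re z$. Then $\eta=a^2$, and \eqref{cond} reads
\[
d\sin^2(\arg z)<\frac{2(p+1)}{p-1}.
\]
As $|\arg z|\to\frac\pi2$, this reduces to energy-subcriticality. For $d=3$ it holds for all $p$ exactly when $|\Im z|\le\sqrt2\Re z$.
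\end{remark}

\begin{remark}[What remains open]
We do not determine the threshold between the ratios $\sqrt2$ and $15$, and we do not expect either constant to be optimal. The exponent $p_0(z)$ is not explicit, and we make no claim about the stability of the blowup. For $p>5$ we do not address uniqueness for unbounded data.
\end{remark}

\subsection{Methodology}

For real $z$ the energy density is a subsolution of the heat equation. For complex coefficients this fails, but the failure is a divergence, and the dissipation controls its flux. Testing against a Gaussian wider than the heat kernel gives a monotone quantity, in the spirit of Struwe \cite{St} and Giga-Kohn \cite{GK}. The flux is absorbed as in Davies' method of exponential weights \cite{Da}. For \eqref{CGL} we find that the energy in a ball of radius $\ell$ is $O(\ell^{\kappa})$ for every $\kappa<d\cos^2(\arg z)$. The exponent does not depend on $p$.

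For the blowup we use $p$ as a large parameter, so that the nonlinearity acts as the constraint $|u|\le1$. We owe this point of view to the NLS construction in \cite{OAI}, where, as we understand it, the constraint is saturated in a core. Our profile has the opposite structure. It solves the linear equation in a ball, and the constraint is saturated on the whole \emph{exterior} of the ball. This exterior state exists because of the dissipation, and it degenerates as $\Re z\to0$. A monotone quantity for Kummer's equation lets us match the two regions when $p=\infty$. A Lyapunov functional and a topological argument of Wa\.zewski type then give a profile for finite $p$. Finally we place the profile on $\M^3$ by the usual finite-codimensional stability argument (compare \cite{BCGS}), carried out in $L^\infty$.

\textbf{Layout.} Section \ref{se2} proves Theorem \ref{thC}, and Section \ref{se3} deduces Theorem \ref{thA}. Section \ref{se4} constructs the self-similar profile, and Section \ref{se5} proves Theorem \ref{thB}. The last two sections do not use the monotonicity formula.

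\textbf{Notations.} Throughout,
\[
\e=\frac1{p-1},\qquad F(u)=\frac{|u|^{p+1}}{p+1},\qquad\langle v,w\rangle=\Re(v\bar w),
\]
with contraction by $g$ for tensors. We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ for $X\lesssim Y\lesssim X$. Spatial integrals use the Riemannian measure, and $f'(u)$ is the real-linear differential of $f$.

\section{Well-posedness theory}\label{se2}

\subsection{The linear propagator and the blowup criterion}

For $\Re z>0$, the operator $\partial_t-z\Delta_g$ is a parabolic system in the sense of Petrovskii. The parametrix construction \cite[Chapter 9]{Fr} gives the kernel $k_t$ of $e^{tz\Delta_g}$ with
\begin{equation}\label{ker}
|k_t(x,y)|\le Ct^{-d/2}e^{-d_g(x,y)^2/Ct},\qquad0<t\le1 .
\end{equation}
It also shows that, in a coordinate chart, $k_t$ differs from the kernel with coefficients frozen at $y$ by at most $\sqrt t$ times a bound of this form.

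By \eqref{ker} and the contraction principle, each $u_0\in L^\infty$ generates a unique maximal mild solution of \eqref{GCGL}, bounded on compact subintervals of $[0,T_{\max}[$. If $T_{\max}<\infty$, then $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T_{\max}$. Since $f'$ is locally H\"older continuous, Schauder estimates show that $\nabla^3u$ and $\partial_t\nabla u$ are continuous for $t>0$. This justifies the computations below.

\subsection{A monotonicity formula}

In the rest of this section the hypotheses of Theorem \ref{thC} are in force, and constants do not depend on the solution. For $\beta>0$, set
\[
\vartheta_\beta=\frac{\sqrt d\,|\beta a-b|}{2\sqrt\beta},\qquad\eta_\beta=\frac{a^2+b^2/\beta}{2(1-\vartheta_\beta)} .
\]
If $ab\ne0$, the choice $\beta=|b/a|$ gives $\vartheta_\beta=\sqrt{d(ab)_-}$ and $\eta_\beta=\eta$. If $a=0$ (respectively $b=0$), then $\vartheta_\beta\to0$ and $\eta_\beta\to\eta$ as $\beta\to\infty$ (respectively $\beta\to0$). By \eqref{cond}, we may therefore fix $\beta,\alpha>0$ with
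\begin{equation}\label{alpha}
\vartheta_\beta<1,\qquad\alpha(1+\eta_\beta)<1,\qquad(1-\alpha)d<\frac{2(p+1)}{p-1}=2+4\e .
\end{equation}
We put $e(u)=\frac12|\nabla u|^2+\beta F(u)$.

\begin{proposition}[Weighted energy inequality]\label{prW}
Let $u$ solve \eqref{GCGL}. Let $\phi=G\chi^2$, where $G>0$ and $\chi$ are smooth and $\chi$ has compact support in space. Then
\begin{equation}\label{wei}
\frac{\mathrm d}{\mathrm dt}\int e(u)\phi\le\int e(u)\Big(\partial_t\phi+\Delta_g\phi+\eta_\beta\frac{|\nabla\phi|^2}{\phi}+C\phi\Big),
\end{equation}
where the quotient is taken to be zero on $\{\phi=0\}$.
\end{proposition}

\begin{proof}
Write $f=f(u)$. Since $\langle w,iw\rangle=0$ and the Ricci tensor is symmetric,
\begin{align*}
\langle\nabla u,i\nabla\Delta_gu\rangle&=\nabla^j\langle\nabla^ku,i\nabla_j\nabla_ku\rangle,\\
\langle\nabla u,i\nabla f\rangle&=\nabla^j\langle\nabla_ju,if\rangle+\langle i\Delta_gu,f\rangle .
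\end{align*}
We also have $\Delta_gF(u)=\langle f,\Delta_gu\rangle+\langle\nabla f,\nabla u\rangle$. With Bochner's formula, these identities give
\begin{align*}
(\partial_t-\Delta_g)e(u)={}&\operatorname{div}J-D+(\beta a-b)\langle i\Delta_gu,f\rangle-(1+\beta)\langle\nabla f,\nabla u\rangle\\
&-\mathrm{Ric}(\nabla u,\nabla u)+\gamma\big(|\nabla u|^2+\beta|u|^{p+1}\big),
\end{align*}
where
\[
D=|\nabla^2u|^2+\beta|f|^2,\qquad J_j=a\langle\nabla^ku,i\nabla_j\nabla_ku\rangle-b\langle\nabla_ju,if\rangle .
\]
The convexity of $F$ gives $\langle\nabla f,\nabla u\rangle\ge0$. The inequality $|\Delta_gu|\le\sqrt d\,|\nabla^2u|$ gives
\[
|(\beta a-b)\langle i\Delta_gu,f\rangle|\le\vartheta_\beta D .
\]
Hence $(\partial_t-\Delta_g)e(u)\le\operatorname{div}J-(1-\vartheta_\beta)D+Ce(u)$. By the Cauchy-Schwarz inequality, $|J|^2\le2(a^2+b^2/\beta)e(u)D$, so that
\[
|J||\nabla\phi|\le(1-\vartheta_\beta)D\phi+\eta_\beta e(u)\frac{|\nabla\phi|^2}{\phi}.
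\]
Multiplying by $\phi$ and integrating by parts yields \eqref{wei}.
\end{proof}

\begin{proposition}[Morrey estimate]\label{prM}
There is $r_0>0$ such that, if $0<2\ell\le r\le r_0$ and $4r^2<t_0<T_{\max}$, then for every $x_0$,
\begin{equation}\label{mor}
\ell^{-d}\int_{B(x_0,\ell)}e(u(t_0))\lesssim r^{-2-4\e}\Big(\frac r\ell\Big)^{(1-\alpha)d}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal C_r=\,]t_0-r^2,t_0]\times B(x_0,r)$, where $2r_0$ is less than the injectivity radius.

\emph{Step 1: the bound at scale $r$.} Let $\zeta$ be a standard parabolic cutoff, equal to $1$ on $\mathcal C_r$ and to $0$ outside $\mathcal C_{2r}$. Fix $k\ge2+4\e$. Testing \eqref{GCGL} with $\bar u\zeta^k$ gives
\[
\frac{\mathrm d}{\mathrm dt}\int|u|^2\zeta^k+\int\big(|\nabla u|^2+2|u|^{p+1}\big)\zeta^k\le Cr^{-2}\int|u|^2\zeta^{k-2}\le\int|u|^{p+1}\zeta^k+Cr^{d-2-4\e}.
\]
The last step is Young's inequality, with $k-2\ge2k/(p+1)$. Therefore
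\begin{equation}\label{loc}
\iint_{\mathcal C_r}e(u)\lesssim r^{d-4\e}.
\end{equation}

\emph{Step 2: descent to scale $\ell$.} Set $\varrho=d_g(x,x_0)$, $\tau=t_0+\ell^2-t$ and
\[
G=\tau^{-\alpha d/2}e^{-\alpha\varrho^2/4\tau}.
\]
On $B(x_0,r_0)$ we have $\Delta_g\varrho^2\ge2d-C\varrho^2$. By \eqref{alpha}, for small $r_0$,
\[
\partial_tG+\Delta_gG+\eta_\beta\frac{|\nabla G|^2}G\le\frac{\alpha\varrho^2}{4\tau^2}\big(\alpha(1+\eta_\beta)-1+C\tau\big)G\le0\quad\text{on }\mathcal C_r .
\]
Let $\chi$ be a parabolic cutoff equal to $1$ on $\mathcal C_{r/2}$ and to $0$ outside $\mathcal C_r$. On $\mathcal C_r\setminus\mathcal C_{r/2}$ we have $G+r|\nabla G|\lesssim r^{-\alpha d}$. Thus \eqref{wei} and Gr\"onwall's inequality give
\[
\ell^{-\alpha d}\int_{B(x_0,\ell)}e(u(t_0))\lesssim\int e(u(t_0))G\chi^2\lesssim r^{-\alpha d-2}\iint_{\mathcal C_r}e(u).
\]
Together with \eqref{loc}, this proves \eqref{mor}.
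\end{proof}

\subsection{Global well-posedness}

\begin{proof}[Proof of Theorem \ref{thC}]
Put $\kappa=\frac{(1-\alpha)d}{2(p+1)}$, so that $\kappa<\e$ by \eqref{alpha}. Let $T<T_{\max}$ with $T\le\min\{1,r_0^2\}$, and set
\[
M=\sup_{0<t\le T}t^\e\|u(t)\|_{L^\infty}<\infty .
\]
For $0<t\le T$ and $0<\delta\le\frac1{64}$, apply \eqref{mor} with $t_0=(1-\delta)t$, $r=\sqrt t/4$ and $\ell=\sqrt{\delta t}$. By H\"older's inequality, the average of $|u(t_0)|$ on any ball of radius $\ell$ is at most $Ct^{-\e}\delta^{-\kappa}$. By \eqref{ker}, the same bound holds for $e^{\delta t(1+ia)\Delta_g}u(t_0)$ in $L^\infty$. Duhamel's formula on $[t_0,t]$ now gives
\[
M\le C\delta^{-\kappa}+C\delta(M^p+M).
\]
If $M\ge1$, we take $\delta=\delta_*M^{1-p}$ with a small constant $\delta_*$, and obtain $M\lesssim M^{\kappa/\e}$. Since $\kappa<\e$, it follows that $M\le C$ in all cases. This bound does not depend on the datum, so we can apply it from any initial time. This proves $T_{\max}=\infty$ and \eqref{univ}. Finally, $(d-2)\eta\le2$ means $d\eta/(1+\eta)\le2$, which implies \eqref{cond}.
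\end{proof}

\section{Decay estimates and asymptotic profile}\label{se3}

With \eqref{univ} available, the splitting into mean and fluctuation used in \cite{CLSZ} works for every power.

\begin{proof}[Proof of Theorem \ref{thA}]
Global existence and \eqref{univ} follow from Theorem \ref{thC} and Remark \ref{rem1}.

(i) The mass identity and H\"older's inequality give $\frac{\mathrm d}{\mathrm dt}\|u\|_{L^2}^2\le-C^{-1}\|u\|_{L^2}^{p+1}$. Hence $\|u(t)\|_{L^2}\lesssim t^{-\e}$. For $t\ge1$ we have $|f(u)|\lesssim|u|$ by \eqref{univ}. Duhamel's formula and \eqref{ker} then yield
\[
\|u(t+1)\|_{L^\infty}\lesssim\|u(t)\|_{L^2}+\int_t^{t+1}(t+1-t')^{-3/4}\|u(t')\|_{L^2}\dd t'\lesssim t^{-\e}.
\]
For bounded times, (i) is contained in \eqref{univ}.

(ii) Let $\lambda_1$ be the first nonzero eigenvalue of $-\Delta_g$. By (i),
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|\nabla u\|_{L^2}^2\le-\Re z\|\Delta_gu\|_{L^2}^2+\frac Ct\|\nabla u\|_{L^2}^2\le\Big(-\lambda_1\Re z+\frac Ct\Big)\|\nabla u\|_{L^2}^2 .
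\]
Also $\|\nabla u(1)\|_{L^2}\le C$, by (i) and parabolic smoothing. Poincar\'e's inequality gives (ii) for any $\lambda<\lambda_1\Re z$.

(iii) By (i) and (ii), $m'=-zf(m)+O(e^{-\lambda t})$. Let $\lambda'=\lambda/2p$. If $|m(t)|\le e^{-\lambda't}$ for all large $t$, the solution is fast. Otherwise $|m(t)|>e^{-\lambda't}$ at arbitrarily large times. At a large time where $|m|=e^{-\lambda't}$, we have
\[
|m|'\ge-Ce^{-p\lambda't}>-\lambda'e^{-\lambda't}.
\]
Hence $|m(t)|>e^{-\lambda't}$ for all large $t$. Writing $m=|m|e^{i\theta}$, we obtain
\[
(|m|^{1-p})'=(p-1)\Re z+O(e^{-\lambda t/2}),\qquad\theta'=-\Im z\,|m|^{p-1}+O(e^{-\lambda t/2}).
\]
Integrating these two equations in turn gives the expansion of $m$.
\end{proof}

\section{Self-similar profiles}\label{se4}

From now on $|\Im z|\ge15\Re z>0$. By complex conjugation and a change of time scale, we may assume
\[
z=c+is,\qquad c^2+s^2=1,\qquad0<c<\tfrac1{15},\qquad s>0.99 .
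\]
Let $\mu=\e+i\omega$ with $\omega>0$, and let $\tau=T-t$. The function
\begin{equation}\label{ustar}
u_*(t,x)=\tau^{-\mu}U(\sigma),\qquad\sigma=\frac{|x|^2}{4\tau},
\end{equation}
solves \eqref{CGL} on $\R^3$ if and only if
\begin{equation}\label{prof}
\sigma U''+\tfrac32U'-\bar z(\sigma U'+\mu U)=|U|^{p-1}U .
\end{equation}

\begin{theorem}[Existence of the profile]\label{thP}
For all sufficiently large $p$ there are $\omega>0$ and a smooth solution $U$ of \eqref{prof} on $[0,\infty[$ with
\begin{equation}\label{tail}
|U(\sigma)|\sim(1+\sigma)^{-\e},\qquad|\sigma U'(\sigma)|\lesssim|U(\sigma)| .
\end{equation}
\end{theorem}

Where $U\ne0$, the quantities $Y=\sigma U'/U$ and $N=\sigma|U|^{p-1}$ satisfy
\begin{equation}\label{ric}
\sigma Y'+Y^2+\tfrac12Y-\bar z\sigma(Y+\mu)=N .
\end{equation}

\subsection{The saturated exterior state}

For $0\le\e\le\frac18$, put $k=\frac12-2\e$ and
\[
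q_\e(\sigma)=-\omega\int_0^\infty\Big(1+\frac v{c\sigma}\Big)^ke^{-v}\dd v,\qquad N_\e=-q_\e^2-s\sigma(q_\e+\omega)+\e^2-\frac\e2 .
\]
Then $\sigma q_\e'+kq_\e=c\sigma(q_\e+\omega)$. Consequently $Y=-\e+iq_\e$ solves \eqref{ric} with $N_\e$ in place of $N$. An integration by parts gives
\[
-\sigma(q_\e+\omega)=\frac{k\omega}c\int_0^\infty\Big(1+\frac v{c\sigma}\Big)^{k-1}e^{-v}\dd v .
\]
We read off from these formulas that
\begin{equation}\label{qprop}
q_\e'>0,\qquad-\frac\omega{2c\sigma}\le q_\e+\omega<0,\qquad0<N_\e'\lesssim\sigma^{-2}.
\end{equation}
The last bound is uniform for bounded $\omega$ and for $\sigma$ bounded away from $0$. We write $q=q_0$.

\subsection{The limit problem}

When $p=\infty$, equation \eqref{prof} is linear in the region $|U|<1$. Its regular solution is Kummer's function
\[
U_0(\sigma)={}_1F_1\big(i\omega;\tfrac32;\bar z\sigma\big),
\]
which is entire in $(\omega,\sigma)$. Set $Y_0=\sigma U_0'/U_0=P+iQ$. By \eqref{ric},
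\begin{align}
\sigma P'&=\big(c\sigma-\tfrac12-P\big)P+Q^2+s\sigma(Q+\omega),\label{eqP}\\
\sigma Q'&=c\sigma(Q+\omega)-\tfrac12Q-(s\sigma+2Q)P.\label{eqQ}
\end{align}
Near $0$ we have $Y_0=\frac23\omega(s+ic)\sigma+O(\sigma^2)$, so $P$ is initially positive. As long as $P\ge0$, the modulus $|U_0|$ increases and $Y_0$ stays finite. Let $\sigma_*=\sigma_*(\omega)\in\,]0,\infty]$ be the first positive zero of $P$. When it is finite, we define the mismatch with the exterior state by
\[
\Theta(\omega)=Q(\sigma_*)-q(\sigma_*).
\]

\begin{lemma}[Transversality]\label{leT}
Let $0<\omega\le\frac s{2c}$. If $\sigma_*<\infty$ and $\Theta(\omega)\ge0$, then
\[
P'(\sigma_*)<0,\qquad\omega<\frac s{2c},\qquad Q\ge q\ \text{ on }]0,\sigma_*].
\]
\end{lemma}

\begin{proof}
Write $zY_0=D_1+iD_2$, so that $D_1=cP-sQ$. Equation \eqref{ric} gives
\[
\sigma D_1'+\big(\tfrac12+P+sD_2\big)D_1=\sigma P+cD_2^2 .
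\]
The right hand side is positive on $]0,\sigma_*[$, so $D_1>0$ on $]0,\sigma_*]$. In other words, $sQ<cP$ there, and in particular $Q(\sigma_*)<0$.

Next, \eqref{ric} yields the three identities
\begin{align*}
\big(\sigma|U_0|^2|Y_0+i\omega|^2\big)'&=|U_0|^2\big(2c\sigma|Y_0+i\omega|^2+\omega(Q+\omega)+2\omega^2P\big),\\
\big(|U_0|^2P\big)'&=|U_0|^2\Big(cP+s(Q+\omega)-\frac P{2\sigma}+\frac{|Y_0|^2}\sigma\Big),\\
\big(|U_0|^2|Y_0|^2\big)'&=|U_0|^2\Big(\Big(2c-\frac1\sigma\Big)|Y_0|^2+2\omega(sP+cQ)\Big).
\end{align*}
Hence the function
\[
\mathcal F=|U_0|^2\big(s\sigma|Y_0+i\omega|^2-\omega P-\omega|Y_0|^2\big)
\]
satisfies $\mathcal F(0)=0$ and
\[
\mathcal F'-2c\mathcal F=\omega|U_0|^2\Big(\frac P{2\sigma}+cP-2c\omega Q\Big)>0\quad\text{on }]0,\sigma_*[ .
\]
For the sign we used $sQ<cP$ and $2c\omega\le s$. Thus $\mathcal F(\sigma_*)>0$. Since also $P'(\sigma_*)\le0$, we have at $\sigma=\sigma_*$
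\begin{equation}\label{two}
s\sigma(Q+\omega)^2>\omega Q^2,\qquad-s\sigma(Q+\omega)\ge Q^2>0 .
\end{equation}
In particular $q\le Q<-\omega$ at $\sigma_*$. By \eqref{qprop} and \eqref{two},
\[
\omega^2<Q^2\le s\sigma|q+\omega|\le\frac{s\omega}{2c},
\]
which proves $\omega<s/2c$.

Suppose that $P'(\sigma_*)=0$. Then $s\sigma|Q+\omega|=Q^2$ at $\sigma_*$, and \eqref{two} gives $|Q+\omega|>\omega$. It follows that $|Q+\omega|>|Q|/2$, and so $s\sigma+2Q<0$. By \eqref{eqQ}, we have $Q'=c\omega+(c-\frac1{2\sigma})Q$ at $\sigma_*$. This expression is affine in $Q$, and it is positive for $Q=0$ and for $Q=q$. Hence $Q'(\sigma_*)>0$. Differentiating \eqref{eqP}, we find
\[
\sigma P''=(s\sigma+2Q)Q'+s(Q+\omega)<0\quad\text{at }\sigma_* .
\]
This is impossible, because $P>0$ to the left of $\sigma_*$. Therefore $P'(\sigma_*)<0$.

Finally, let $W=\sigma^{1/2}e^{-c\sigma}|U_0|^2$. From \eqref{eqQ},
\[
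\big(W(Q-q)\big)'=-\frac{WP}\sigma(s\sigma+2q).
\]
Since $s\sigma+2q$ is increasing, the minimum of $W(Q-q)$ on $[0,\sigma_*]$ is attained at an endpoint. The limit at $0$ is positive, and the value at $\sigma_*$ is nonnegative. Hence $Q\ge q$.
\end{proof}

\begin{lemma}[Small frequencies]\label{leS}
If $\omega>0$ is small enough, then $\sigma_*<\infty$ and $\Theta(\omega)>0$.
\end{lemma}

\begin{proof}
As $\omega\to0$, the function $Y_0/(\omega\sigma)$ converges uniformly on $[0,5]$ to $Y_1/\sigma$, where $Y_1$ is the regular solution of $\sigma Y_1'+\frac12Y_1=\bar z\sigma(Y_1+i)$. Explicitly,
\[
Y_1+i=\frac{ie^{\bar z\sigma}}{2\sqrt\sigma}\int_0^\sigma\frac{e^{-\bar zt}}{\sqrt t}\dd t,\qquad\frac q\omega+1=-\frac{e^{c\sigma}}{2\sqrt\sigma}\int_\sigma^\infty\frac{e^{-ct}}{\sqrt t}\dd t .
\]
The sign of $\Re Y_1$ is that of $\int_0^{s\sigma}e^{cv/s}\sin v\,(s\sigma-v)^{-1/2}\dd v$. It is positive for $0<s\sigma\le\pi$. For $s\sigma=3\pi/2$, divide the integral by $e^{c\pi/s}$. The contribution of $[0,\pi]$ is then at most $2(\pi/2)^{-1/2}$. The contribution of $[\pi,3\pi/2]$ is at most
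\[
-\int_0^{\pi/2}\frac{\cos v}{\sqrt v}\dd v\le-\int_0^{\pi/2}\frac{1-2v/\pi}{\sqrt v}\dd v=-\frac43\Big(\frac\pi2\Big)^{1/2}.
\]
The sum is negative because $\pi>3$. Hence $\sigma_*\in[3,5]$ for small $\omega$.

It remains to show that $|Y_1+i|<|q/\omega+1|$ on $[3,5]$. Integrating along the ray $t=\sigma+zv$, $v\ge0$, gives $|\int_\sigma^\infty e^{-\bar zt}t^{-1/2}\dd t|\le\sigma^{-1/2}$. Therefore
\[
\Big|\int_0^\sigma\frac{e^{-\bar zt}}{\sqrt t}\dd t\Big|\le\sqrt\pi+\frac1{\sqrt\sigma},\qquad\int_\sigma^\infty\frac{e^{-ct}}{\sqrt t}\dd t\ge\sqrt{\frac\pi c}-2\sqrt\sigma .
\]
The claim follows, since on $[3,5]$
\[
2\sqrt\sigma+\frac1{\sqrt\sigma}\le\frac{11}{\sqrt5}<5<\sqrt\pi\big(\sqrt{15}-1\big).\qedhere
\]
\end{proof}

\begin{proposition}[Matching for $p=\infty$]\label{prL}
There is $\omega_*>0$ such that $\sigma_*$ and $\Theta$ are finite and analytic near $\omega_*$, and
\[
\Theta(\omega_*)=0,\qquad P'(\sigma_*)<0,\qquad N_0(\sigma_*)>0\qquad\text{at }\omega=\omega_* .
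\]
Moreover, there are $\omega_1<\omega_*<\omega_2$, arbitrarily close to $\omega_*$, with $\Theta(\omega_1)>0>\Theta(\omega_2)$.
\end{proposition}

\begin{proof}
Let $\Omega$ be the set of $\omega\in\,]0,s/2c]$ with $\sigma_*<\infty$ and $\Theta>0$. It is nonempty by Lemma \ref{leS}. Put $\omega_*=\sup\Omega$, and take $\omega_n\in\Omega$ with $\omega_n\to\omega_*$ and $\sigma_*(\omega_n)\to\bar\sigma\in\,]0,\infty]$. By Lemma \ref{leT} and continuity, the solution with $\omega=\omega_*$ satisfies $|U_0|\ge1$, $P\ge0$ and $Q\ge q$ on $]0,\bar\sigma[$.

We use the asymptotics ${}_1F_1(a;b;\zeta)\sim\frac{\Gamma(b)}{\Gamma(a)}e^\zeta\zeta^{a-b}$, valid for $\zeta\to\infty$ along a ray in $\Re\zeta>0$ and $a\notin\{0,-1,\dots\}$ \cite[\S13.7]{DLMF}. Together with $\frac{\mathrm d}{\mathrm d\zeta}{}_1F_1(a;b;\zeta)=\frac ab\,{}_1F_1(a+1;b+1;\zeta)$, it gives $Y_0/\sigma\to\bar z$. Thus $Q\to-\infty$ while $q\to-\omega$, and so $\bar\sigma<\infty$. Then $P(\bar\sigma)=0$, which shows that $\sigma_*(\omega_*)\le\bar\sigma$ and $\Theta(\omega_*)\ge0$.

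Lemma \ref{leT} now gives $P'(\sigma_*)<0$ and $\omega_*<s/2c$. By the implicit function theorem, $\sigma_*$ and $\Theta$ are analytic near $\omega_*$. We have $\Theta\le0$ to the right of $\omega_*$ and $\Theta(\omega_n)>0$. Hence $\Theta(\omega_*)=0$, and by analyticity $\Theta<0$ immediately to the right of $\omega_*$. Finally, \eqref{eqP} gives $N_0(\sigma_*)=-\sigma_*P'(\sigma_*)>0$ at $\omega_*$.
\end{proof}

\subsection{A Lyapunov functional in the exterior region}

By Proposition \ref{prL} and \eqref{qprop}, we can fix $\sigma_-\in\,]0,\sigma_*(\omega_*)[$ such that
\begin{equation}\label{Nb}
N_\e\sim1,\qquad0<N_\e'\lesssim\sigma^{-2},\qquad|q_\e|\lesssim1\qquad\text{on }[\sigma_-,\infty[,
\end{equation}
uniformly for $\omega$ near $\omega_*$ and small $\e$. In the rest of this section, constants depend only on $z$ and on these bounds. In particular, they do not depend on $\e$.

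For a solution of \eqref{prof}, set
\[
\rho=\ln(\sigma^\e|U|),\qquad\xi=\xi_1+i\xi_2=Y+\e-iq_\e .
\]
Then $N=e^{\rho/\e}$, and \eqref{ric} becomes
\begin{equation}\label{sys}
\rho'=\frac{\xi_1}\sigma,\qquad\xi'=\Big(\bar z-\frac{k+2iq_\e+\xi}\sigma\Big)\xi+\frac{N-N_\e}\sigma .
\end{equation}
For $|\xi|\le1$ and $\sigma\ge\sigma_-$, it follows that
\begin{equation}\label{rough}
\xi_1'=\frac{N-N_\e}\sigma+O(|\xi|),\qquad(\xi_1^3)'\ge-C|\xi|^2,\qquad|(\xi_2^2)'|\le C|\xi|^2 .
\end{equation}

\begin{lemma}\label{leL}
There are constants $\delta_0,\kappa,C>0$ and a function $L_0(\sigma,\rho,\xi)$, smooth also in $\omega$, with the following properties. Put $L=L_0+\kappa\xi_1^3$. In the region $\sigma\ge\sigma_-$, $|\rho|\le\delta_0$, $|\xi|\le\delta_0$:
\begin{enumerate}
\item[(a)] $L_0'\ge C^{-1}|\xi|^2$ and $L'\ge C^{-1}|\xi|^2$ along solutions of \eqref{sys};
\item[(b)] $L\le C\e$ if $\xi=0$;
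\item[(c)] $\min\{L_0,L\}\ge C^{-1}|\xi|^2-C(|\rho|+\e)$ if $\rho\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set
\[
K=\frac{|\xi|^2}{2N_\e},\qquad h=\frac{\e N}{N_\e}-\rho+C_0\e .
\]
Since $N=e^{\rho/\e}$, we can choose $C_0$ so that $h\ge|\rho|$. The inequality $(x-1)e^x\ge-1$ gives $\rho N\ge\e N-\e$, and therefore
\begin{equation}\label{coer}
\rho(N-N_\e)\ge C^{-1}h-C\e .
\end{equation}
When we differentiate $K-h$, the terms containing $N-N_\e$ cancel:
\begin{equation}\label{Kh}
(K-h)'=\Big(2c-\frac{2(k+\xi_1)}\sigma-\frac{N_\e'}{N_\e}\Big)K+\frac{\e NN_\e'}{N_\e^2}\ge\Big(c-\frac{C_1}{\sigma^2}\Big)K .
\end{equation}
To compensate the negative term we add a cross term. Let
\[
H=K-h+\frac{\Gamma\rho\,\xi_1}\sigma
\]
with a large constant $\Gamma$. By \eqref{sys}, \eqref{rough} and \eqref{coer},
\[
\Big(\frac{\rho\,\xi_1}\sigma\Big)'\ge\frac{C^{-1}h-C\e}{\sigma^2}-\frac{C|\rho||\xi|}\sigma .
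\]
In the last term of \eqref{Kh} we substitute $K=H+h-\Gamma\rho\xi_1/\sigma$. This gives
\[
H'+\frac{C_1}{\sigma^2}H\ge cK+\frac{(C^{-1}\Gamma-C_1)h-C\Gamma\e}{\sigma^2}-\frac{C\Gamma|\rho||\xi|}\sigma .
\]
Fix $\Gamma$ with $C^{-1}\Gamma-C_1\ge1$. The last term is at most $\frac c2K+C\Gamma^2\rho^2/\sigma^2$ in absolute value, and $\rho^2\le\delta_0h$. For small $\delta_0$ we conclude that, for some constant $C_2$,
\[
H'+\frac{C_1}{\sigma^2}(H+C_2\e)\ge\frac c2K .
\]
Thus $L_0=e^{-C_1/\sigma}(H+C_2\e)$ satisfies (a). By \eqref{rough}, so does $L$ if $\kappa$ is small. Property (b) follows from $h\ge0$. If $\rho\le0$, then $N\le1$ and $h\le|\rho|+C\e$. This gives (c), after decreasing $\delta_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thP}}

The parameters are chosen in the following order:
\begin{itemize}
\item a small $\delta_1>0$;
\item $\omega_1,\omega_2$ as in Proposition \ref{prL}, so close to $\omega_*$ that $|\Theta|\le\delta_1/4$ on $[\omega_1,\omega_2]$;
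\item a small $\lambda_0>0$, then a small $\delta\in\,]0,\delta_1[$, and finally a small $\e$.
\end{itemize}

\emph{Step 1: a family of regular solutions.} For $(\lambda,\omega)$ in the rectangle $\mathcal R=[-\lambda_0,\lambda_0]\times[\omega_1,\omega_2]$, put
\[
\sigma_1=\sigma_*(\omega)+\lambda>\sigma_-,\qquad A=\frac{e^{-\delta}}{\max_{[0,\sigma_1]}|U_0|}.
\]
Let $U$ be the regular solution of \eqref{prof} with $U(0)=A$. It is determined by the Volterra equation
\[
U'(\sigma)=\sigma^{-3/2}e^{\bar z\sigma}\int_0^\sigma t^{1/2}e^{-\bar zt}\big(\bar z\mu+|U|^{p-1}\big)U\dd t,
\]
and it depends continuously on $(\lambda,\omega)$. As long as $|U|\le e^{-\delta/2}$, the potential $|U|^{p-1}$ is at most $e^{-\delta/2\e}$. Gronwall's inequality therefore shows that $U\to AU_0$ in $C^1([0,\sigma_1])$ as $\e\to0$, uniformly on $\mathcal R$.

The function $\ln|U_0|$ has a nondegenerate maximum at $\sigma_*$. Hence, at $\sigma=\sigma_1$,
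\begin{equation}\label{init}
\begin{gathered}
\xi_1=P(\sigma_*+\lambda)+o(1),\qquad\xi_2=\Theta(\omega)+O(\lambda)+o(1),\\
-\delta-C\max\{\lambda,0\}^2+o(1)\le\rho\le-\delta+o(1),
\end{gathered}
\end{equation}
where $o(1)$ refers to $\e\to0$. In particular, $|\xi(\sigma_1)|\le\delta_1$ and $-\delta_1\le\rho(\sigma_1)\le-\delta/2$.

\emph{Step 2: a priori bounds.} Let $\sigma_e\in[\sigma_1,\infty]$ be the first $\sigma\ge\sigma_1$ at which $L\ge\delta$. Consider $\sigma\in\,]\sigma_1,\sigma_e]$, and assume that the solution has stayed in the region of Lemma \ref{leL} up to $\sigma$. By (c), both $L_0$ and $L$ are at least $-C\delta_1$ at $\sigma_1$. Hence (a) gives
\begin{equation}\label{L2}
\int_{\sigma_1}^\sigma|\xi|^2\le C\delta_1,\qquad\kappa\xi_1^3=L-L_0\le C\delta_1 .
\end{equation}
Integrating \eqref{rough}, we get $\xi_1^3\ge-C\delta_1$ and $\xi_2^2\le C\delta_1$. The equation $\rho'=\xi_1/\sigma$ and the Cauchy-Schwarz inequality give $|\rho|\le C\delta_1^{1/2}$. Thus
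\begin{equation}\label{apr}
|\rho|+|\xi|\le C\delta_1^{1/3}<\delta_0/2 .
\end{equation}
By continuity, the solution exists and satisfies \eqref{apr} up to $\sigma_e$.

\emph{Step 3: the topological argument.} Suppose that $\sigma_e<\infty$ on all of $\mathcal R$. Since $L(\sigma_e)\ge\delta>C\e$, property (b) shows that $\xi(\sigma_e)\ne0$. By (a), $L'(\sigma_e)>0$. Hence $\sigma_e$ and $\xi(\sigma_e)$ are continuous on $\mathcal R$. We examine the four sides of $\mathcal R$.

If $\omega=\omega_j$, then (c) and \eqref{init} give
\[
L(\sigma_1)\ge C^{-1}\Theta(\omega_j)^2-C(\lambda_0^2+\delta)-o(1)>\delta .
\]
So $\sigma_e=\sigma_1$. Thus $\xi_2(\sigma_e)$ is positive for $\omega=\omega_1$ and negative for $\omega=\omega_2$.

If $\lambda=-\lambda_0$, then $\xi_1(\sigma_1)\ge C^{-1}\lambda_0$ and $L(\sigma_1)\ge C^{-1}\lambda_0^2-C\delta-o(1)>\delta$. Again $\sigma_e=\sigma_1$, and $\xi_1(\sigma_e)>0$.

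If $\lambda=\lambda_0$, then $\xi_1(\sigma_1)<0$. As long as $\xi_1\le0$, we have $\rho\le-\delta/2$, and so $N=o(1)$. By \eqref{Nb}, \eqref{rough} and \eqref{apr}, it follows that $\xi_1'\le-C^{-1}$ on $[\sigma_1,\min\{\sigma_e,\sigma_1+1\}]$. If $\sigma_e\ge\sigma_1+1$, this contradicts \eqref{L2} for small $\delta_1$. Hence $\sigma_e<\sigma_1+1$ and $\xi_1(\sigma_e)<0$.

The Poincar\'e-Miranda theorem now gives a point of $\mathcal R$ at which $\xi(\sigma_e)=0$. This is a contradiction.

Therefore $\sigma_e=\infty$ for some $(\lambda,\omega)\in\mathcal R$. The corresponding solution is global, and \eqref{apr} gives \eqref{tail} on $[\sigma_1,\infty[$. On $[0,\sigma_1]$ it is close to $AU_0$. So $U$ never vanishes, and it is smooth by the Volterra equation. This proves Theorem \ref{thP}. \qed

\section{Finite time blowup on three-dimensional Riemannian manifolds}\label{se5}

Fix a large $p>5$ and a profile from Theorem \ref{thP}. Constants may now depend on $p$ and $U$. By \eqref{tail}, the solution \eqref{ustar} satisfies
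\begin{equation}\label{ub}
|u_*|+|x||\nabla u_*|\lesssim(\tau+|x|^2)^{-\e},\qquad|f'(u_*)|\lesssim(\tau+|x|^2)^{-1}.
\end{equation}
We put $\Phi(y)=U(|y|^2/4)$.

\subsection{The linearized equation in self-similar variables}

In the variables $y=x/\sqrt\tau$, $\mathsf s=\ln(T/\tau)$ and $\psi=\tau^\mu v$, the linearization of \eqref{CGL} around $u_*$, with a source term, reads
\begin{equation}\label{lin}
\partial_{\mathsf s}\psi=z\Delta\psi-\tfrac12y\cdot\nabla\psi-\mu\psi-zf'(\Phi)\psi+G .
\end{equation}
Let $C_0(\R^3)$ be the real Banach space of continuous complex-valued functions vanishing at infinity.

\begin{lemma}\label{leE}
There are $\nu\in\,]0,\e[$ and a finite-dimensional subspace $Z\subset C_c^\infty(\R^3)$ with the following property. For each continuous $G:[0,\infty[\,\to C_0(\R^3)$ there is a mild solution of \eqref{lin}, depending linearly on $G$, with $\psi(0)\in Z$ and
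\[
\sup_{\mathsf s}e^{\nu\mathsf s}\|\psi(\mathsf s)\|_{L^\infty}\lesssim\sup_{\mathsf s}e^{\nu\mathsf s}\|G(\mathsf s)\|_{L^\infty},
\]
provided the right hand side is finite.
\end{lemma}

\begin{proof}
Without the potential, the evolution is the strongly continuous semigroup
\[
S_0(\mathsf s)\psi(y)=e^{-\mu\mathsf s}\big(e^{(1-e^{-\mathsf s})z\Delta}\psi\big)(e^{-\mathsf s/2}y),\qquad\|S_0(\mathsf s)\|\lesssim e^{-\e\mathsf s}.
\]
Let $S$ be the semigroup with the potential. Since $f'(\Phi)$ vanishes at infinity, the Arzel\`a-Ascoli theorem shows that $f'(\Phi)S_0(\mathsf s)$ is compact for $\mathsf s>0$. By Duhamel's formula, $S(\mathsf s)-S_0(\mathsf s)$ is compact. So the essential growth bound of $S$ is at most $-\e$.

We apply the spectral theory of quasi-compact semigroups \cite[Section V.3]{EN} to the complexification. It gives $0<\nu_-<\nu<\nu_+<\e$ and a finite-rank projection $\Pi$ commuting with $S$ such that $S$ is a group on the range of $\Pi$, and
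\[
\|S(\mathsf s)(1-\Pi)\|\lesssim e^{-\nu_+\mathsf s},\qquad\|S(-\mathsf s)\Pi\|\lesssim e^{\nu_-\mathsf s},\qquad\mathsf s\ge0 .
\]
By density, there is $Z\subset C_c^\infty(\R^3)$ which $\Pi$ maps bijectively onto its range. Choose $\psi(0)\in Z$ with $\Pi\psi(0)=-\int_0^\infty S(-\mathsf s)\Pi G(\mathsf s)\dd\mathsf s$. Then
\[
\psi(\mathsf s)=S(\mathsf s)(1-\Pi)\psi(0)+\int_0^{\mathsf s}S(\mathsf s-\mathsf s')(1-\Pi)G(\mathsf s')\dd\mathsf s'-\int_{\mathsf s}^\infty S(\mathsf s-\mathsf s')\Pi G(\mathsf s')\dd\mathsf s',
\]
and the estimate follows.
\end{proof}

\subsection{The linearized equation on $\M^3$}

Fix a small $r>0$, and use normal coordinates on $B=B(x_0,3r)$. Let $\chi$ be a standard radial cutoff, equal to $1$ on $B(x_0,r)$ and supported in $B(x_0,2r)$. Put
\[
V=zf'(\chi u_*),\qquad V_*=zf'(u_*).
\]
For functions on $[0,T[\,\times\M^3$ or on $[0,T[\,\times\R^3$, define
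\[
\|v\|_{\mathcal X}=\sup_t\tau^\e\Big(\frac T\tau\Big)^\nu\|v(t)\|_{L^\infty},\qquad\|w\|_{\mathcal Y}=\sup_t\tau^{1+\e}\Big(\frac T\tau\Big)^\nu\|w(t)\|_{L^\infty}.
\]
For $\varphi\in Z$, let $\varphi_T(x)=T^{-\mu}\varphi(x/\sqrt T)$. It is supported in $B$ when $T$ is small.

\begin{lemma}\label{leR}
For small $T$ there is a linear map $\mathcal T:\mathcal Y\to\mathcal X$ on $\M^3$, bounded uniformly in $T$, such that $v=\mathcal Tw$ is a mild solution of
\[
\partial_tv-z\Delta_gv+Vv=w,\qquad v(0)=\varphi_T\ \text{ for some }\varphi\in Z .
\]
\end{lemma}

\begin{proof}
Set
\[
\mathcal G_g(\tilde w,\varphi)(t)=e^{tz\Delta_g}\varphi_T+\int_0^te^{(t-t')z\Delta_g}\tilde w(t')\dd t',
\]
and let $\mathcal G_0$ be the same operator on $\R^3$. By \eqref{ker} and $\nu<\e$, both are bounded from $\mathcal Y\times Z$ to $\mathcal X$, uniformly in $T$. It suffices to find a uniformly bounded right inverse of
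\[
\mathcal A_g:(\tilde w,\varphi)\mapsto\tilde w+V\mathcal G_g(\tilde w,\varphi).
\]

The Euclidean operator $\mathcal A_0:(\tilde w,\varphi)\mapsto\tilde w+V_*\mathcal G_0(\tilde w,\varphi)$ has such a right inverse. Indeed, given $w$, let $v_0=\mathcal G_0(w,0)$. In self-similar variables, $-V_*v_0$ is a continuous function with values in $C_0(\R^3)$. Lemma \ref{leE} thus provides a solution of
\[
\partial_tv_1-z\Delta v_1+V_*v_1=-V_*v_0,\qquad v_1(0)=\varphi_T,\qquad\|v_1\|_{\mathcal X}\lesssim\|w\|_{\mathcal Y}.
\]
Then $\tilde w=w-V_*(v_0+v_1)$ satisfies $\mathcal A_0(\tilde w,\varphi)=w$.

Now let $w$ be given on $\M^3$. Solve $\mathcal A_0(\tilde w_0,\varphi)=\mathbf 1_Bw$ in this way, and put $\tilde w=\mathbf 1_B\tilde w_0+\mathbf 1_{B^c}w$. Since $V$ is supported in $B$,
\begin{equation}\label{res}
\mathcal A_g(\tilde w,\varphi)-w=\mathbf 1_B\big(V\mathcal G_g(\tilde w,\varphi)-V_*\mathcal G_0(\tilde w_0,\varphi)\big).
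\end{equation}
On the set $|x|\ge R\sqrt\tau$, \eqref{ub} bounds \eqref{res} in $\mathcal Y$ by $CR^{-2}\|w\|_{\mathcal Y}$. On the set $|x|\le R\sqrt\tau$, we have $V=V_*$ for small $T$, and $\tau|V|\lesssim1$. The metric is Euclidean at $x_0$. Hence, by \eqref{ker} and the comparison with the frozen kernel,
\[
\sup_{0<t\le T}\ \sup_{|x|\le R\sqrt T}\big|e^{tz\Delta_g}h(x)-e^{tz\Delta}h_0(x)\big|\le o(1)\big(\|h\|_{L^\infty}+\|h_0\|_{L^\infty}\big)\quad\text{as }T\to0,
\]
uniformly over all bounded $h$ on $\M^3$ and $h_0$ on $\R^3$ which agree on $B$. So on this second set, \eqref{res} is $o(1)\|w\|_{\mathcal Y}$. Taking $R$ large and then $T$ small makes the norm of \eqref{res} at most $\frac12\|w\|_{\mathcal Y}$. A Neumann series gives the right inverse.
\end{proof}

\subsection{Proof of Theorem \ref{thB}}

We look for a solution $u=\chi u_*+v$. The equation for $v$ is
\[
\partial_tv-z\Delta_gv+Vv=\mathcal E+\mathcal N(v),
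\]
where
\begin{align*}
\mathcal E&=-(\partial_t-z\Delta_g)(\chi u_*)-zf(\chi u_*),\\
\mathcal N(v)&=-z\big(f(\chi u_*+v)-f(\chi u_*)-f'(\chi u_*)v\big).
\end{align*}
On radial functions, $\Delta_g-\Delta=O(|x|)\partial_{|x|}$. By \eqref{ub}, the terms produced by the cutoff are bounded, so $|\mathcal E|\le C_r\tau^{-\e}$. Hence
\[
\|\mathcal E\|_{\mathcal Y}\le C_rT .
\]
Since $|f''(u)|\lesssim|u|^{p-2}$ and $\e(p-1)=1$, on the unit ball of $\mathcal X$ we have
\[
\|\mathcal N(v_1)-\mathcal N(v_2)\|_{\mathcal Y}\lesssim\big(\|v_1\|_{\mathcal X}+\|v_2\|_{\mathcal X}\big)\|v_1-v_2\|_{\mathcal X}.
\]
For small $T$, the map $v\mapsto\mathcal T(\mathcal E+\mathcal N(v))$ is therefore a contraction on a ball of radius $C_r'T$ in $\mathcal X$. Its fixed point gives a mild solution $u$ of \eqref{CGL} on $[0,T[$, with datum
\[
u_0=\chi u_*(0)+\varphi_T\in C_c^\infty(\M^3),\qquad\|\varphi\|_{L^\infty}\le C_r'T,
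\]
and
\[
\|\tau^\mu(u-\chi u_*)(t)\|_{L^\infty}\le C_r'T(\tau/T)^\nu .
\]
Outside $B(x_0,r)$ we have $\Phi(d_g(x,x_0)/\sqrt\tau)=O(\tau^\e)$. This proves \eqref{blow}. Undoing the normalization of $z$ only rescales, and possibly conjugates, the profile.

Finally, $\e<\frac14$ because $p>5$. By \eqref{ub},
\[
\|\chi u_*(0)\|_{H^1}^2+\|\chi u_*(0)\|_{L^{p+1}}^{p+1}\lesssim r^{1-4\e}.
\]
The same quantity for $\varphi_T$ is $O(T^{\frac12-2\e})$. Choosing $r$ small and then $T$ small makes the mass and energy of $u_0$ as small as we wish. \qed

\end{document}
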